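\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{hyp}[equation]{Hypothesis}
\newtheorem{rem}[equation]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\g}{\mathfrak g}
\newcommand{\p}{\mathfrak p}
\newcommand{\kk}{\mathfrak k}
\newcommand{\lv}{\mathfrak l}
\newcommand{\bb}{\mathfrak b}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
\newcommand{\E}{\mathcal E}
\newcommand{\GG}{\mathcal G}
\newcommand{\Sw}{\mathcal S}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSp}{GSp}
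\DeclareMathOperator{\PGSp}{PGSp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Mp}{Mp}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\title[Regulators on Siegel threefolds]{Regulators on Siegel threefolds and non-critical\\ values of spinor $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be the motive of rank four attached to a cohomological cuspidal representation of $\PGSp_4(\A)$ of general type. We prove Beilinson's regulator formula, up to an algebraic factor, for the tensor product of $M$ with an elliptic newform of smaller weight and trivial character. It holds at all integers in the range of absolute convergence at which the Deligne cohomology is a line. We prove the same for $M$ itself if the weight is at least $5$ and a special Bessel period does not vanish. This removes the unknown period from a formula of Lemma.
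\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\Pi$ be a cuspidal automorphic representation of $\PGSp_4(\A)$ attached to a holomorphic Siegel eigenform of weight $(k_1,k_2)$, $k_1\ge k_2\ge3$. We assume that $\Pi$ is of general type, that is, its transfer to $\GL_4$ is cuspidal, and we take the member of its packet with generic finite part. Put
\[
a_1=\tfrac12(k_1+k_2-3),\qquad a_2=\tfrac12(k_1-k_2+1).
\]
In the middle cohomology of the Siegel threefold, $\Pi$ cuts out a motive $M$ of rank four. We normalize it to have weight $3$. Its Hodge types are then $(\frac32\pm a_i,\frac32\mp a_i)$, and $L(M,s)=L(s-\frac32,\Pi)$ is the spinor $L$-function.

At the $k_2-2$ integers $m$ with
\begin{equation}\label{range}
a_2+\tfrac32<m\le a_1+\tfrac32
\end{equation}
the value $L(M,m)$ is not critical, and the Deligne cohomology of $M(m)$ is a line. The weak form of Beilinson's conjecture \cite{Be1,DS} predicts a motivic class whose regulator, measured against the Betti and de Rham structures of $M$, is $L(M,m)$.

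Candidates were constructed by Lemma. For one $m$, and under conditions on the weight, he showed that their regulator is $L(M,m)$ times an extra factor \cite{Le} (see also \cite{BCLR}). This factor is made up of a Deligne period $c^\pm(M)$ and an occult period of Harris \cite{Ha}, and its algebraicity was left open. The difficulty is that $c^\pm(M)$ is a $2\times2$ determinant of Betti periods, which the integral representations of $L(s,\Pi)$ do not see. For the tensor product of $M$ with the motive of an elliptic newform, motivic classes were constructed by Hsu--Jin--Sakamoto \cite{HJS} and studied $p$-adically by Loeffler--Zerbes \cite{LZ}. We know of no earlier comparison of their complex regulators with Beilinson's conjecture.

The purpose of this paper is to prove Beilinson's formula in both settings, up to a factor in $\Qb^\times$ and with the exact power of $\pi$. For the tensor product with a newform of trivial character and weight less than $k_1$, the result is unconditional and the levels are arbitrary. For $M$ itself it covers every $m$ in \eqref{range}, provided that $k_2\ge5$ and that a special Bessel period of $\Pi$ is non-zero (Hypothesis \ref{hyp}). See Theorems \ref{thm:tensor} and \ref{thm:spin} for the statements.

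For a scalar-valued form of level one, the non-vanishing means that $L(\frac12,\Pi)L(\frac12,\Pi\otimes\chi)\neq0$ for some odd quadratic character $\chi$ \cite{FM1}. Such forms exist in every large even weight \cite{Bl}. In odd weight the root number excludes them. We do not determine the algebraic factor, and we say nothing about the integrality of the classes or the rank of motivic cohomology.

The regulator is computed by Novodvorsky's integral. This brings in a period $\Omega$, which compares the Whittaker and de Rham rational structures on the generic member of the packet. To relate $\Omega$ to the product $c^+(M)c^-(M)$, we pair Whittaker-normalized classes of complementary type and evaluate the resulting Petersson norm. This technique is used for $\GL_n$ by Grobner--Harris--Lapid \cite{GHL} and for $\GSp_4$ by Chen \cite{Ch2}. Our input is the formulas of Chen--Ichino \cite{CI} and Furusawa--Morimoto \cite{FM2}. For $k_2>6$ a closely related period relation was noted by Loeffler--Rivero \cite{LR}.

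The quotient $c^+(M)/c^-(M)$ needs a different argument. The holomorphic member of the packet and a twist of the generic member have the same theta lift to $\Mp_4$, for two different additive characters. One period of this lift computes the modular symbols of both. We obtain in this way an isomorphism between the two eigenspaces of complex conjugation which respects the Betti structure and interchanges holomorphic and generic classes. A Whittaker coefficient of the lift, together with Poincar\'e duality, then gives the determinant.

Changing the additive character goes back to Waldspurger \cite{Wa} in rank one, and reading cycle integrals off a theta lift goes back to Shintani and Kudla--Millson. The passage from Bessel periods to metaplectic Whittaker coefficients is due to Furusawa \cite{Fu} and is also the basis of \cite{FM1}.

\section{Notation and conventions}

\subsection{Groups and periods}
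We view $\Qb$ inside $\C$ and write $x\sim y$ if $x\in\Qb^\times y$. Our $L$-functions have no archimedean factors. Finitely many Euler factors may be omitted, since they are non-zero algebraic numbers at the points we consider. Adelic quotients $[\,\cdot\,]$ carry Tamagawa measures, and $\psi$ is the standard character of $\Q\backslash\A$.

Write $G=\PGSp_4=\SO(U)$ with $U=\Q e\oplus U_0\oplus\Q e'$. Here $e,e'$ is a hyperbolic pair and $U_0$ is the sum of a hyperbolic plane and $\langle1\rangle$. The Siegel parabolic, which stabilizes $\Q e$, has Levi factor $L=\GL_1\times G_0$, where $G_0=\SO(U_0)$, and unipotent radical $R\cong U_0$. An element $t\in\GL_1$ sends $(e,e')$ to $(te,t^{-1}e')$.

For a cusp form $\varphi$ and $x\in U_0(\Q)$, let $\varphi_x$ be the Fourier coefficient along $R$ for the character $\psi((x,\cdot))$. If $(x,x)=D\neq0$, the stabilizer $T_x$ of $x$ in $G_0$ is the norm one torus of $\Q[X]/(X^2-D)$. The Bessel periods are
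\[
B_{x,\Lambda}(\varphi)=\int_{[T_x]}\varphi_x(t)\Lambda(t)^{-1}\,dt .
\]
We write $B_x$ or $B_D$ for the \emph{special} one, with $\Lambda=1$. Up to translation it depends only on the square class of $D$.

Quadratic characters are viewed on $G(\A)$ through the similitude. Let $H$ be the subgroup $\GL_2\times_{\GL_1}\GL_2$ of $\GSp_4$. In $[H]$ we divide by the centre of $\GSp_4$.

\subsection{Discrete series}\label{s:ds}
Choose an algebraic orthogonal basis of $U(\R)$ consisting of vectors $u_1,u_2,u_3$ of norm $1$ and $v_1,v_2$ of norm $-1$, with $u_1,u_2,v_1\in U_0(\R)$. It defines $K=\SO(3)\times\SO(2)$ and the complex Cartan decomposition $\g=\kk\oplus\p$. Let $\kappa\in G_0(\R)$ change the signs of $u_2$ and $v_1$. It lies outside the identity component of $G(\R)$.

Let $V$ be the representation of $G$ of highest weight $(a_1-\frac32,a_2-\frac12)$. There are two discrete series with the infinitesimal character of $V$, the holomorphic one $\Pi^h_\infty$ and the generic one $\Pi^g_\infty$. On the identity component, $\Pi^*_\infty=D^*\oplus\kappa D^*$ for $*=h,g$, where $D^h$ gives forms of type $(3,0)$ and $D^g$ gives forms of type $(1,2)$.

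The minimal $K$-type $\tau^*$ of $D^*$ is the Cartan product of a $K$-type of $\wedge^3\p$ and a $K$-type of $V$. These are generated by the highest vectors for the $\theta$-stable Borel subalgebra attached to $D^*$. The projection
\[
\gamma^*:\wedge^3\p\otimes V\longrightarrow\tau^*
\]
spans $H^3(\g,K,D^*\otimes V^\vee)$ \cite[II.5]{BW}. We use it to give $\tau^*$ a $\Qb$-structure.

\subsection{Automorphic representations}\label{s:aut}
Throughout, $\Pi^g=\Pi_\infty^g\otimes\Pi_f$ is a globally generic cuspidal representation of $G(\A)$ with cuspidal transfer to $\GL_4$. It is tempered \cite{Ca}. The representation $\Pi^h=\Pi^h_\infty\otimes\Pi_f$ is cuspidal as well. Both have multiplicity one, $\Pi^g$ is the only generic member of its near equivalence class, and this class contributes only to cuspidal cohomology in degree $3$ \cite{GeT,We}. In $L$-functions we just write $\Pi$.

The $\Qb$-valued Whittaker functions form a $\Qb$-structure on $\Pi_f$. We normalize the embeddings $\iota^*$ of $\Pi^*_\infty\otimes\Pi_f$ into cusp forms as follows. For $\iota^h$, algebraic vectors are to give Siegel modular forms with algebraic Fourier coefficients.

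For $\iota^g$, put $(\lambda_1,\lambda_2)=(k_1,2-k_2)$. The space $\tau^g$ has an algebraic basis $w_k$, $0\le k\le\lambda_1-\lambda_2$, of weights $(k-\lambda_1,-k-\lambda_2)$ for $\SO(2)^2\subset H(\R)$. We require the Whittaker function of $\iota^g(w_k\otimes v)$ to be $W_k\cdot v$, where $W_k$ is Moriyama's function \cite[\S3.2]{Mo}. Up to a non-zero algebraic constant, its value at $\diag(y_1,y_2,y_1^{-1},y_2^{-1})^{1/2}$ is
\begin{multline}\label{Wk}
e^{-2\pi y_2}\iint(4\pi^3y_1)^{\frac{\lambda_1+1-k-s_1}2}(4\pi y_2)^{\frac{\lambda_2+k-s_2}2}\,\frac{\Gamma(s_1+k)}{\Gamma(s_1)}\\
\times\Gamma(\tfrac{s_1+s_2+1}2-\lambda_2)\Gamma(\tfrac{s_1+s_2+1}2)\Gamma(\tfrac{s_1}2)\Gamma(-\tfrac{s_2}2)\,\frac{ds_1\,ds_2}{(2\pi i)^2},
\end{multline}
on vertical lines with $\Re s_1>0>\Re s_2>-1-\Re s_1$. This is the normalization of \cite{CI}.

We write $\varphi^*$ for any non-zero algebraic vector in $\iota^*(\tau^*\otimes\Pi_f)$. Complex conjugation followed by $\kappa$ preserves both normalizations, as the archimedean functions involved are real up to algebraic constants.

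\subsection{The motive and its periods}\label{s:motive}
Let $S$, $S_H$ and $Y$ be the Shimura varieties of $\GSp_4$, $H$ and $\GL_2$, of sufficiently small level. Let $\V$ be the sheaf of weight $0$ on $S$ attached to $V\cong V^\vee$. Set
\[
M=\Hom_{G(\A_f)}\bigl(\Pi_f,\varinjlim H^3(S,\V)\bigr).
\]
We regard its realizations $M_B$ and $M_{dR}$ as $\Qb$-structures on a four-dimensional complex space $M_\C$. The involution $F_\infty$ is induced by $\kappa$, and its eigenspaces $M^\pm$ are planes.

The Poincar\'e pairing $\langle\ ,\ \rangle$ is algebraic on $M_B$, and $\langle\ ,\ \rangle_{dR}=(2\pi i)^{-3}\langle\ ,\ \rangle$ is algebraic on $M_{dR}$. Since $F_\infty$ reverses orientation, $M^+$ is dual to $M^-$. Deligne's period $c^\pm$ is the determinant of $M^\pm_\C\to M_\C/F^2$ in Betti and de Rham bases \cite{De}.

The maps $\gamma^*$ and $\iota^*$ define classes $\omega^h,\omega^g\in M_\C$, and $F^2M_\C$ is spanned by $\omega^h$ and $F_\infty\omega^g$. Put $n_*=\langle\omega^*,F_\infty\omega^*\rangle$. By the last remark of \S\ref{s:aut},
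\[
n_h/n_g\sim\|\varphi^h\|^2/\|\varphi^g\|^2 .
\]
Let $\omega^*_\pm$ be the components of $\omega^*$ in $M_\C^\pm$, and let $\Delta^\pm$ be the determinant of $(\omega^h_\pm,\omega^g_\pm)$ in a basis of $M_B^\pm$. Hodge types give
\begin{equation}\label{gram}
\langle\omega^*_-,\omega^*_+\rangle=\tfrac12n_*,\qquad\langle\omega^h_\mp,\omega^g_\pm\rangle=0,\qquad\Delta^+\Delta^-\sim n_hn_g .
\end{equation}

By the $q$-expansion principle, $\pi^{(k_1+k_2)/2}\omega^h\in M_{dR}$. (The usual factor $(2\pi i)^{k_1+k_2}$ is reduced by the Tate twist which brings the coefficients to weight $0$.) Define the \emph{Whittaker period} $\Omega$ by
\[
\Omega^{-1}\omega^g\in M_{dR}+F^2M_\C .
\]
By duality, $\pi^3\Omega n_g^{-1}F_\infty\omega^g$ lies in $M_{dR}+\C\omega^h$. We have thus found a generator of $\wedge^2F^2M_{dR}$. As $M_{dR}/F^2$ is dual to $F^2M_{dR}$ under $\langle\ ,\ \rangle_{dR}$, we get
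\begin{equation}\label{cDelta}
c^\mp\sim\pi^{(k_1+k_2)/2-3}\,\Omega\,\Delta^\pm/n_g .
\end{equation}

\section{A cohomological interpretation of Novodvorsky's integral}\label{s:nov}

\subsection{The integral}
Let $\sigma$ be the representation of $\GL_2(\A)$ attached to a holomorphic eigenform of weight $\ell_2$, cuspidal or not, with $1\le\ell_2\le k_1$. We twist it so that its central character $\varepsilon$ has finite order. Put $\ell_1=2a_2+1-\ell_2$.

For an algebraic Schwartz function $\Phi$ on $\A_f^2$, let $E(h,\Phi,s)$ be the Eisenstein series of weight $\ell_1$ whose section is $y^se^{i\ell_1\theta}$ at infinity and
\[
|\det h|^s\int_{\A_f^\times}\Phi((0,t)h)\,\varepsilon(t)|t|^{2s}\,d^\times t
\]
at the finite places. Let $f\in\sigma$ be holomorphic with algebraic Fourier coefficients, and let $\varphi^g$ have weight $(-\ell_1,-\ell_2)$. Set
\[
I(s)=\pi^{\ell_2/2-s}\int_{[H]}\varphi^g(h)\,E(h_1,\Phi,s)\,f(h_2)\,dh .
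\]

\begin{prop}\label{p:zeta}
Suppose that $s>0$, that $(s,\varepsilon)\ne(1,1)$, and that $u=s+\ell_1/2$ is a positive integer. Then for suitable $\varphi^g$, $\Phi$ and $f$,
\[
I(s)\sim\pi^{5/2-4s}L(s,\Pi\times\sigma).
\]
\end{prop}

\begin{proof}
The integral unfolds to an Euler product of integrals of Whittaker functions, whose unramified factors are those of $L(s,\Pi\times\sigma)$ \cite{No}, \cite[\S8]{LPSZ}. Only the cuspidality of $\varphi^g$ is used for this.

At a remaining prime take $\Phi$ supported near $(0,1)$. The local integral then runs over the $\GL_2$ in the Klingen parabolic. On this group the Whittaker function of $\varphi^g$ can be any algebraic function with compact support modulo the unipotent subgroup. So the local integral can be made a non-zero algebraic constant.

The Tamagawa measure contributes $\pi^{-2}$, the inverse volume of $S_H$ up to an algebraic number. With $k=\ell_2-\lambda_2$, the archimedean integral is
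\[
\int_0^\infty\!\!\int_0^\infty W_k(y_1,y_2)\,y_1^{s-1}y_2^{\ell_2/2-1}e^{-2\pi y_2}\,d^\times y_1\,d^\times y_2 .
\]
Insert \eqref{Wk}. Mellin inversion in $y_1$ sets $s_1=2u-1$ and gives the factor $2(4\pi^3)^{1-s}$. The integral over $y_2$ is $(4\pi)^{1-\ell_2/2}\Gamma(\ell_2-1-\frac{s_2}2)$. By Barnes' first lemma the integral over $s_2$ is
\[
2\,\frac{\Gamma(u)\Gamma(u-\lambda_2)\Gamma(u+\ell_2-1)\Gamma(u+\ell_2-1-\lambda_2)}{\Gamma(2u-1+k)}\in\Q^\times .
\]
The remaining gamma factors are rational, except for $\Gamma(u-\frac12)\sim\pi^{1/2}$. Hence the archimedean integral is $\sim\pi^{9/2-3s-\ell_2/2}$. Multiplying by $\pi^{-2}\pi^{\ell_2/2-s}$ gives the claim.
\end{proof}

\subsection{The Whittaker period as a critical value}

\begin{cor}\label{c:Omega}
If $\ell_1$ and $\ell_2$ are positive and odd, and $L(\ell_1/2,\Pi\times\sigma)\ne0$, then
\[
\Omega\sim\pi^{5/2-2\ell_1}L(\ell_1/2,\Pi\times\sigma).
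\]
\end{cor}

\begin{proof}
This is the argument of \cite{Ha,LPSZ}. At $s=\ell_1/2$, the series $\pi^{-\ell_1}E$ is holomorphic with algebraic Fourier coefficients. Thus $\pi^{(\ell_1+\ell_2)/2}\cdot\pi^{-\ell_1}E\otimes f$ is an algebraic section of an automorphic line bundle on $S_H$, normalized to weight $0$ as in \S\ref{s:motive}.

The graded piece of $M_{dR}$ containing $\Omega^{-1}\omega^g$ is the $\Pi_f$-part of the cuspidal coherent $H^2$ of a toroidal compactification of $S$ \cite[VI.5]{FC}. Restriction to $S_H$ and Serre duality are defined over $\Qb$. The Serre pairing is $(2\pi i)^{-2}\int_{S_H}$, which is $\int_{[H]}$ up to an algebraic factor. So $I(\ell_1/2)\in\Qb\,\Omega$, and Proposition \ref{p:zeta} applies.
\end{proof}

\section{A relation between the Whittaker period and $c^+c^-$}

\subsection{A Bessel period of extreme weight}
Let $\rho=\det^{k_2}\otimes\Sym^{k_1-k_2}$ be the weight of our modular forms. We identify $U_0$ with the symmetric $2\times2$ matrices $T$.

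\begin{lem}\label{l:bessel}
There are $x$ with $(x,x)<0$ and a character $\Lambda$ of $[T_x]$, of weight $\pm(a_2-\frac12)$ on $T_x(\R)\cong\SO(2)$, such that $B_{x,\Lambda}\neq0$ on $\Pi^h$.
\end{lem}

\begin{proof}
We need a Fourier coefficient $a(T)$ with a non-zero component in one of the extreme weight spaces of $\rho$ for $\SO(T)$. This is clear if $k_1=k_2$.

Otherwise the non-extreme weight spaces add up to $T\cdot\Sym^{k_1-k_2-2}$, and there is a non-zero polynomial map $T\mapsto Q(T)\in\rho^\vee$ which annihilates them. If the lemma failed, the operator $Q(\partial/\partial Z)$ would kill all the holomorphic forms attached to $\Pi_f$. By density of rational points it would kill all their translates under $\operatorname{Sp}_4(\R)$. These span a dense space of $\rho$-valued holomorphic functions, since for $k_2\ge3$ the $K$-finite holomorphic functions form an irreducible module. Hence $Q=0$, a contradiction.
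\end{proof}

\subsection{Two Petersson norms}

\begin{prop}\label{p:norms}
We have
\[
\|\varphi^g\|^2\sim\pi^{-1}L(1,\Pi,\Ad),\qquad\|\varphi^h\|^2\sim\pi^{-k_1-k_2-7/2}\,\Omega^{-1}L(1,\Pi,\Ad).
\]
\end{prop}

\begin{proof}
By \cite[Theorem 2.1]{CI}, and \cite{Ch1} for arbitrary level, $\|\varphi^g\|^2$ is an algebraic multiple of $\pi^{3\lambda_1-\lambda_2+5}$ times the completed adjoint $L$-value, divided by the completed zeta values at $2$ and $4$. Now $3\lambda_1-\lambda_2+5=4a_1+2a_2+8$. The adjoint gamma factor is $\sim\pi^{-4a_1-2a_2-6}$, and the product of the zeta values is $\sim\pi^3$. This gives the first relation.

For the second, take $x$ and $\Lambda$ as in Lemma \ref{l:bessel}. The representation $\sigma$ induced from $\Lambda$ has weight $2a_2$ and an odd quadratic central character $\varepsilon$. For decomposable $\varphi\in\Pi^h$ and a large finite set $\Sigma$ of places, Theorem 1.2 of \cite{FM2} gives
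\begin{equation}\label{FM}
\frac{|B_{x,\Lambda}(\varphi)|^2}{\|\varphi\|^2}\sim\frac{\zeta(2)\zeta(4)}{L(1,\varepsilon)}\cdot\frac{L(\frac12,\Pi\times\sigma)}{L(1,\Pi,\Ad)}\prod_{v\in\Sigma}\alpha_v .
\end{equation}
Here $\alpha_v$ is the integral of the normalized matrix coefficient of $\varphi_v$ against the Bessel character of $(T_xR)(\Q_v)$. The integral over $R(\Q_p)$ is a stable one, and $T_x(\R)$ has volume $1$.

Let $\varphi$ be the translate of some $\varphi^h$ by an algebraic element of $L(\R)$ which makes $T$ a scalar matrix. Choose it so that $B_{x,\Lambda}(\varphi)\ne0$. This period is a finite sum of Fourier coefficients, so $|B_{x,\Lambda}(\varphi)|^2\sim e^{-4\pi\tr T}$.

Each $\alpha_p$ is algebraic. If $T_x(\Q_p)$ is compact, it is a finite sum. Otherwise, averaging over a small open subgroup of $\GL_1(\Z_p)$ confines the integral to the region where $(x,r)$ is bounded. Thus $\alpha_p$ is a finite sum of absolutely convergent integrals of matrix coefficients over $T_x\ltimes x^\perp$. This group lies in a Borel subgroup of $\SO(2,2)$, where the Cartan decomposition is explicit. Casselman's asymptotic formula then expresses $\alpha_p$ by finitely many convergent multiple geometric series, with polynomial weights and algebraic data.

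At infinity the matrix coefficient on $R(\R)$ is an entry of $\rho(Z)^{-1}$, where $Z=1-iX/2$. It has the form $\det Z^{-k_2}q(Z^{-1})$, with $q$ algebraic and homogeneous of degree $k_1-k_2$. For $q$ in the irreducible space of polynomials of type $(m_1,m_2)$ we have \cite[XI.2.3]{FK}
\[
\int_{A>0}e^{-\tr AZ}q(A)\det A^{k_2-\frac32}\,dA=\sqrt\pi\,\Gamma(k_2+m_1)\Gamma(k_2+m_2-\tfrac12)\,\frac{q(Z^{-1})}{\det Z^{k_2}},
\]
and the constant lies in $\Q^\times\pi$. Fourier inversion evaluates the integrand at $A=4\pi T$, with a Jacobian $\sim\pi^3$. Hence $\alpha_\infty\in\Qb\,\pi^{k_1+k_2-1}e^{-4\pi\tr T}$.

Since $\zeta(2)\zeta(4)/L(1,\varepsilon)\sim\pi^5$, formula \eqref{FM} shows that $L(\frac12,\Pi\times\sigma)\ne0$ and
\[
\|\varphi^h\|^2\sim\pi^{-k_1-k_2-4}L(1,\Pi,\Ad)/L(\tfrac12,\Pi\times\sigma).
\]
Finally, $\Omega\sim\pi^{1/2}L(\frac12,\Pi\times\sigma)$ by Corollary \ref{c:Omega} with $\ell_1=1$.
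\end{proof}

\begin{prop}\label{p:product}
We have $c^+c^-\sim\pi^{-17/2}\,\Omega$.
\end{prop}

\begin{proof}
By \eqref{gram} and \eqref{cDelta}, $c^+c^-\sim\pi^{k_1+k_2-6}\Omega^2\|\varphi^h\|^2/\|\varphi^g\|^2$. Now apply Proposition \ref{p:norms}.
\end{proof}

\section{Modular symbols}

\subsection{An archimedean test vector}
Put $j=k_2-3$. The Cartan product $v_L=e'^{\,j}(e\wedge e')^{a_2-1/2}\in V$ is fixed by $G_0$, and $t\in\GL_1$ acts on it by $t^{-j}$. Let $\lv$ be the complex Lie algebra of $L$. The space $\p_L=\p\cap\lv$ has the basis $u_1\wedge v_1$, $u_2\wedge v_1$, $u_3\wedge v_2$. Let $X_L\in\wedge^3\p$ be the product of these three vectors, and put
\[
z^*=\gamma^*(X_L\otimes v_L)\in\tau^*.
\]
This vector is fixed by the group $K_L$ of rotations in the $(u_1,u_2)$-plane. The first half of the next proof uses an open orbit, as in \cite{Su}.

\begin{lem}\label{l:test}
We have $z^*\neq0$. A $K_L$-invariant linear form on $D^*$ which is an eigenvector for $\lv$ and vanishes at $z^*$ is zero.
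\end{lem}

\begin{proof}
The Borel subalgebra $\bb$ attached to $D^*$ can be taken to be the stabilizer of a flag built from the isotropic vectors $u_1+iu_3$ and $v_1\pm iv_2$, in one order or the other. In each case $\bb\cap\lv=0$ by inspection, so $\g=\lv\oplus\bb=\lv\oplus\bar\bb$.

It follows that $V=U(\bar\bb)v_L$ and $\p=\p_L\oplus(\bar\bb\cap\p)$. Hence $v_L$ has a non-zero component along the highest weight line of $V$, and $X_L$ has one along $\wedge^3(\bb\cap\p)$. Thus $z^*\neq0$, and $z^*$ spans the $K_L$-fixed line of $\tau^*$.

Let $\beta$ be a linear form as in the statement. It vanishes on $\tau^*$. Let $\p^\pm$ be spanned by the vectors $x_i^\pm=u_i\wedge(v_1\pm iv_2)$. Applying $\kappa$ if necessary, we may assume that $\tau^*$ has type $(l,w)$ for $\SO(3)\times\SO(2)$ with $w>0$. Since $\g=\lv+\p^-+\kk$, it suffices to show that $\beta$ vanishes on each $E_n=(\p^-)^n\tau^*$. In the holomorphic case $E_1=0$ and we are done.

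In the generic case we use Blattner's formula. It bounds the multiplicity of $(l',w')$ by the number of ways to write $(l'-l,w'-w)$ as a sum of vectors $(1,1)$, $(0,1)$, $(1,-1)$. So $E_n$ is either zero, or irreducible and equal to the whole isotypic component of type $(l+n,w-n)$. Moreover $(l-1,w+1)$ does not occur, and we put $E_{-1}=0$.

We argue by induction on $n\ge1$, and may assume $E_n\ne0$. Realize $E_{n-1}$ as harmonic polynomials of degree $l+n-1$ in $y_1,y_2,y_3$. Let $q$ be the zonal harmonic of degree $l+n-2$, and let $z_i\in E_{n-1}$ be the harmonic projection of $y_iq$. The vectors $\sum_ix_i^\pm z_i$ have $\SO(3)$-type $l+n-2$. Hence
\[
\textstyle\sum_ix_i^-z_i=0,\qquad\sum_ix_i^+z_i\in E_{n-2}.
\]
Add these relations. As $\p_L$ is spanned by $x_1^++x_1^-$, $x_2^++x_2^-$ and $x_3^+-x_3^-$, we get
\[
2x_3^-z_3\in\p_LE_{n-1}+E_{n-2}.
\]
So $\beta(x_3^-z_3)=0$. But $x_3^-z_3$ is a Cartan product of non-zero vectors, and so spans the $K_L$-fixed line of $E_n$. Therefore $\beta$ vanishes on $E_n$.
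\end{proof}

\subsection{A rational linear form}
For a cusp form $\varphi$ put
\[
P(\varphi)=\int_0^\infty\!\!\int_{[G_0]}\varphi(th)\,t^j\,dh\,d^\times t .
\]
This converges by rapid decay. It is invariant under $G_0(\A)$, and in particular under $\kappa$. By Lemma \ref{l:test}, either $P$ vanishes on $\Pi^*$, or
\begin{equation}\label{Pfactor}
P\circ\iota^*=\beta^*\otimes P^*,\qquad P^*(v)=P(\iota^*(z^*\otimes v)),
\end{equation}
where $P^*\ne0$ and the form $\beta^*$ on $\Pi^*_\infty$ depends only on $(k_1,k_2)$.

The number $P^*(v)$ is the integral of $\omega^*(v)$ over the three-dimensional modular symbol of $\R_+\times G_0$, with coefficient $v_L$ \cite{AsB}. (We fix the Haar measure accordingly.) Such symbols are rational Borel--Moore cycles, and $M$ is a summand of cohomology with compact support. We obtain a $\Qb$-rational linear map
\[
M_B\longrightarrow\Hom_{G_0(\A_f)}(\Pi_f,\Qb),\qquad\omega\mapsto P_\omega ,
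\]
whose complexification sends $\omega^*$ to $P^*$. Since $\kappa X_L=-X_L$ and $\kappa v_L=v_L$, we have $P_{F_\infty\omega}=-P_\omega$. So the map factors through $M^-$.

\subsection{Non-vanishing}

\begin{lem}\label{l:limit}
Let $k_2\ge5$ and $d<0$, and suppose that $B_d\neq0$ on $\Pi^h$. Then $P^h\neq0$. If moreover $B_d=0$ on $\Pi^g$, then $P^h$ is not a multiple of $P^g$.
\end{lem}

\begin{proof}
We first show that for every cusp form
\begin{equation}\label{dom}
\int_0^\infty\!\!\int_{[G_0]}\sum_{y\in U_0(\Q)}|\varphi_y(th)|\,t^j\,dh\,d^\times t<\infty .
\end{equation}
Let $h$ have height $\eta\gg1$ in a Siegel set of $G_0\cong\operatorname{PGL}_2$, where the measure is $\eta^{-2}d\eta$. Only $y$ in a fixed lattice contribute, and the image of this lattice under $h^{-1}$ has successive minima of size $\eta^{-1},1,\eta$. Thus
\[
\textstyle\sum_y(1+t\|h^{-1}y\|)^{-4}\ll\eta\,(1+t^{-3}).
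\]
By Cauchy--Schwarz and Parseval, the sum in \eqref{dom} is bounded by $\eta^{1/2}(1+t^{-3/2})$ times the supremum of finitely many derivatives of $\varphi$ on $R(\A)th$. That supremum is $O((1+t)^{-A})$ for every $A$. As $j\ge2$, \eqref{dom} follows.

Let $(x,x)=d$. Fix $v\in\Pi_f$ and a compact open subgroup $K_0\subset G_0(\A_f)$ which fixes $v$, and put $\varphi=\iota^*(z^*\otimes v)$. Let $\xi_n\in C_c^\infty(R(\A_f))$ have as Fourier transform the characteristic function of $K_0x+n!\,U_0(\hat\Z)$. By dominated convergence and Witt's theorem,
\[
\lim_{n\to\infty}P^*(\xi_nv)=C\int_0^\infty\!\!\int_{T_x(\R)\backslash G_0(\R)}B_x(th\cdot\varphi)\,t^j\,dh\,d^\times t ,\qquad C>0 .
\]
If $B_d=0$ on $\Pi^g$, this limit is zero for $*=g$.

Now let $*=h$. Only one component of $G_0(\R)$ contributes. After a translation which makes $T=1$, the integral becomes
\[
b(v)\int_{\GL_2(\R)^+}(\rho(g)z^h,z^h)\,e^{-2\pi\tr g\,{}^t\!g}\det(g)^j\,dg .
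\]
Here the linear form $b$ is non-zero, because $B_d\neq0$ on $\Pi^h$. The integrand is positive, because $z^h$ is fixed by $\SO(2)$ and $\rho(g)$ is positive definite when $g$ is. So the limit is non-zero for some $v$. Both assertions follow.
\end{proof}

\section{A relation between $c^+/c^-$ and two central values}

In this section we make the following assumption.

\begin{hyp}\label{hyp}
We have $k_2\geq5$, and $B_d$ is non-zero on $\Pi^h$ for some $d<0$.
\end{hyp}

Let $\chi$ be the character of $\Q(\sqrt d)$ and $\Pi'=\Pi\otimes\chi$. Objects attached to $\Pi'$ are marked by a prime. As $\chi$ is trivial on $T_x(\A)$ when $(x,x)=d$, the hypothesis holds for $\Pi'$ too.

We identify $\Pi'^*_\infty$ with $\Pi^*_\infty$ by the map which is $1$ on $D^*$ and $-1$ on $\kappa D^*$. Multiplication by $\chi$ then turns $\iota^*$ into a correctly normalized $\iota'^*$. It identifies $M_B$ with $M'_B$ and $\omega^*$ with $\omega'^*$. Since $\chi$ is odd, it identifies $M^\pm$ with $M'^\mp$.

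\subsection{Theta lifts}
For $a\in\Q^\times$ and $\Phi\in\Sw(U(\A)^2)$, let $\theta_a(\varphi,\Phi)$ be the theta lift of $\varphi$ to $\Mp_4$ for the character $\psi(a\,\cdot)$.

For an irreducible representation $\Sigma_v$ of $G(\Q_v)$, the coinvariants of $\Sw(U(\Q_v)^2)\otimes\Sigma_v$ have a unique irreducible quotient, and this quotient determines $\Sigma_v$ \cite{Ho,AB,GS,GT}. Hence a non-zero cuspidal lift, in either direction, is irreducible, and the theta integral is the tensor product of the local quotient maps.

Let $\widetilde W_b$ be the Whittaker coefficient on $\Mp_4$ whose character on the Siegel unipotent radical is given by $\diag(0,b)$. By Furusawa \cite{Fu}, if $(x,x)=b/a$ then
\begin{equation}\label{thetaW}
\widetilde W_b(\theta_a(\varphi,\Phi))=\int\Phi(g^{-1}e,g^{-1}x)\,B_x(g\varphi)\,dg ,
\end{equation}
the integral being over $G(\A)$ modulo the stabilizer of $(e,x)$. This is non-zero for some data if and only if $B_{b/a}$ is non-zero. In the other direction, if $\widetilde W_b\neq0$ on a cuspidal representation of $\Mp_4$, then its lift to $G$ for $\psi(b\,\cdot)$ is non-zero and generic \cite{Fu}.

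We need a second period. For a form $f$ on $\Mp_4$, let $f_0$ be its Siegel Fourier coefficient at $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$, and put
\[
\widetilde P(f)=\int_0^\infty f_0(\diag(t,t^{-1}))\,t^j\,d^\times t ,
\]
where $\diag(t,t^{-1})$ lies in the Siegel Levi. The pairs in $U(\Q)^2$ which contribute to $\theta_a(\varphi,\Phi)_0$ form the orbit of $(e,e'/a)$, with stabilizer $G_0$. On this pair $\diag(t,t^{-1})$ acts as $t\in L$ does. Unfolding gives
\begin{equation}\label{thetaP}
\widetilde P(\theta_a(\varphi,\Phi))=\int_{G_0(\A)\backslash G(\A)}\Phi(g^{-1}e,g^{-1}e'/a)\,P(g\varphi)\,dg .
\end{equation}
All integrals converge absolutely. Indeed both vectors of a pair are non-zero, so the sum of $|\Phi|$ over the orbit decays rapidly as $t\to0$ and $t\to\infty$, with moderate growth in $g$. The orbit is closed, so \eqref{thetaP} is non-zero for some data if and only if $P$ is.

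\begin{lem}\label{l:theta}
We have
\[
\theta_1(\Pi^h)=\theta_d(\Pi'^g)\neq0,\qquad\theta_1(\Pi^g)=\theta_d(\Pi'^h)\neq0
\]
as spaces of cusp forms. Moreover, $B_d$ vanishes on $\Pi^g$ and $\Pi'^g$, whereas $B_1$ does not.
\end{lem}

\begin{proof}
Let $\Sigma$ be one of $\Pi^h$, $\Pi^g$, suppose that $B_d\ne0$ on $\Sigma$, and let $b/a\in d\,\Q^{\times2}$. Then $\widetilde W_b\neq0$ on $\widetilde\Sigma=\theta_a(\Sigma)$.

Both $\widetilde\Sigma$ and its lift to $G$ for $\psi(b\,\cdot)$ are cuspidal. Otherwise the tower property would give $\Sigma$ Satake parameters of absolute value $p^{1/2}$ or more. The lift to $G$ is generic and nearly equivalent to $\Sigma\otimes\chi$, so it is $\Pi'^g$.

By adjunction, $\theta_b(\Pi'^g)$ is not orthogonal to $\widetilde\Sigma$, and hence is isomorphic to it. The two spaces are equal, because representations of $\Mp_4$ with generic parameter have multiplicity one \cite{GI}. By \eqref{thetaW}, $B_1\neq0$ on $\Pi'^g$.

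Taking $\Sigma=\Pi^h$ and $(a,b)=(1,d)$ gives the first identity. If $B_d$ were non-zero on $\Pi^g$, we would also get $\theta_1(\Pi^g)=\theta_1(\Pi^h)$, which is impossible at the real place. The other assertions follow on exchanging $\Pi$ and $\Pi'$ and taking $(a,b)=(d,1)$.
\end{proof}

The period $B_1$ is Novodvorsky's integral for $L(s,\Pi)$ at $s=\frac12$ \cite{No}. Its normalized non-archimedean factors are Laurent polynomials in $p^{-s}$, with algebraic coefficients on algebraic Whittaker functions. The period $B_d$ of a holomorphic form is a finite sum of Fourier coefficients. Thus
\begin{equation}\label{Bfactor}
B_1\circ\iota^g=L(\tfrac12,\Pi)\cdot b^g_\infty\otimes b^g_f,\qquad B_d\circ\iota^h=b^h_\infty\otimes b^h_f,
\end{equation}
where the $b^*_f$ are defined over $\Qb$ and the $b_\infty^*$ depend only on $(k_1,k_2,d)$. In particular, $L(\frac12,\Pi)L(\frac12,\Pi')\neq0$.

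\subsection{A rational map between the two eigenspaces}

\begin{prop}\label{p:J}
There is a $\Qb$-linear isomorphism $J:M_B^-\to M_B^+$ such that
\[
J\omega^h_-=\lambda\,\omega^g_+,\qquad J\omega^g_-\in\C\,\omega^h_+,\qquad\lambda\sim C/L(\tfrac12,\Pi'),
\]
where $C\in\C^\times$ depends only on $(k_1,k_2,d)$.
\end{prop}

\begin{proof}
The two representations of $\Mp_4$ in Lemma \ref{l:theta} have the same finite part $\widetilde\Pi_f$. With $\Sw_f=\Sw(U(\A_f)^2)$, we have quotient maps
\[
t_1:\Sw_f\otimes\Pi_f\to\widetilde\Pi_f,\qquad t_d:\Sw_f\otimes\Pi'_f\to\widetilde\Pi_f .
\]
The Weil representations are defined over $\Qb$. By uniqueness of the irreducible quotient, so are the kernels of $t_1$ and $t_d$. Two $\Qb$-structures on $\widetilde\Pi_f$ are proportional, so we may scale $t_1$ and $t_d$ to be rational for the same one.

For $\omega\in M_\C^-$, define a linear form on $\Sw_f\otimes\Pi_f$ by
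\[
p_1(\omega)(\Phi\otimes v)=\int_{G_0(\A_f)\backslash G(\A_f)}\Phi(g^{-1}e,g^{-1}e')\,P_\omega(gv)\,dg ,
\]
using a rational measure. Define $p_d(\omega')$ for $\omega'\in M'^-_\C$ in the same way, with $e'/d$ in place of $e'$. The orbits are closed, so these integrals are finite sums. Hence $p_1$ and $p_d$ are rational for the Betti structures, and $p_1(\omega)=0$ only if $P_\omega=0$. The same holds for $p_d$.

By Lemma \ref{l:limit}, $P$ is non-zero on $\Pi^h$ and $\Pi'^h$. By \eqref{thetaP} and Lemma \ref{l:theta} it is then non-zero on $\Pi'^g$ and $\Pi^g$. So $P^g$ and $P'^g$ are non-zero by \eqref{Pfactor}. The second part of Lemma \ref{l:limit} now shows that $p_1$ and $p_d$ are injective.

Write $\theta_1(\Pi^h)\cong\widetilde\Pi_\infty\otimes\widetilde\Pi_f$. Fix the two archimedean quotient maps onto $\widetilde\Pi_\infty$, in a way depending only on $(k_1,k_2,d)$. Together with $t_1$ and $t_d$, the theta integrals of $\iota^h$ and $\iota'^g$ define two embeddings $\vartheta,\vartheta'$ of $\widetilde\Pi_\infty\otimes\widetilde\Pi_f$ with the same image. So $\vartheta=\mu\vartheta'$ for some $\mu\in\C^\times$.

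By \eqref{Pfactor} and \eqref{thetaP}, the forms $p_1(\omega^h_-)$ and $p_d(\omega'^g_-)$ descend to $\widetilde\Pi_f$, and
\[
\widetilde P\circ\vartheta=A\otimes p_1(\omega^h_-),\qquad\widetilde P\circ\vartheta'=A'\otimes p_d(\omega'^g_-).
\]
The non-zero forms $A,A'$ on $\widetilde\Pi_\infty$ depend only on $(k_1,k_2,d)$. They must be proportional, say $A'=C_1A$. Then
\[
p_1(\omega^h_-)=C_1\mu\,p_d(\omega'^g_-).
\]
In the same way $p_1(\omega^g_-)$ is a non-zero multiple of $p_d(\omega'^h_-)$. Thus $p_1$ and $p_d$ have the same image in the dual of $\widetilde\Pi_f$. The map $J=p_d^{-1}p_1$ from $M^-$ to $M'^-=M^+$ is rational and has the required shape, with $\lambda=C_1\mu$.

It remains to compute $\mu$. By \eqref{thetaW} and \eqref{Bfactor},
\[
\widetilde W_d\circ\vartheta=w_\infty\otimes w_f,\qquad\widetilde W_d\circ\vartheta'=L(\tfrac12,\Pi')\cdot w'_\infty\otimes w'_f .
\]
All four forms are non-zero, and $w_\infty,w'_\infty$ depend only on $(k_1,k_2,d)$.

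The forms $w_f$ and $w_f'$ are defined over $\Qb$. Indeed, where $y_1=g^{-1}e$ is $p$-adically small, $\Phi$ is invariant under $(y_1,y_2)\mapsto(y_1,y_2+uy_1)$ for $u\in p^{-1}\Z_p$, while the Bessel function is multiplied by $\psi(\pm u)$. So this region contributes nothing to \eqref{thetaW}. For almost all $p$, ``small'' just means imprimitive. What is left is a finite sum of algebraic numbers.

Hence $w_\infty=C_2w'_\infty$ and $\mu\sim C_2/L(\frac12,\Pi')$. Put $C=C_1C_2$.
\end{proof}

\subsection{The two Deligne periods}
We shall use the theorem of Jiang--Sun--Tian \cite{JST} for the transfer of $\Pi$ to $\GL_4$. It provides non-zero numbers $\Theta_\pm$ such that, for all Dirichlet characters $\varepsilon$ and all integers $n$ with $|n|\le a_2-\frac12$,
\begin{equation}\label{JST}
L(\tfrac12+n,\Pi\otimes\varepsilon)\in\Qb\,\pi^{2n}\,\Theta_{(-1)^n\varepsilon(-1)} .
\end{equation}

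\begin{prop}\label{p:periods}
Under Hypothesis \ref{hyp},
\[
c^+\sim\pi^{-4}L(\tfrac12,\Pi),\qquad c^-\sim\pi^{-4}L(\tfrac12,\Pi'),\qquad\Omega\sim\pi^{1/2}L(\tfrac12,\Pi)L(\tfrac12,\Pi').
\]
\end{prop}

\begin{proof}
The bilinear form $\langle x,Jy\rangle$ on $M_B^-$ is $\Qb$-valued. By \eqref{gram}, its matrix in the basis $(\omega^h_-,\omega^g_-)$ has zero diagonal. Its off-diagonal entries are $\alpha=\frac12\lambda n_g$ and some $\alpha'$.

The alternating part of the form and its determinant show that $(\alpha-\alpha')/\Delta^-$ and $\alpha\alpha'/(\Delta^-)^2$ are algebraic. So $\alpha/\Delta^-$ is a root of a quadratic polynomial over $\Qb$. As $\alpha\neq0$,
\[
\Delta^-\sim C\,n_g/L(\tfrac12,\Pi').
\]
Exchanging $\Pi$ and $\Pi'$ gives $\Delta^+\sim C\,n_g/L(\frac12,\Pi)$ with the same $C$. By \eqref{cDelta},
\[
c^+/c^-\sim L(\tfrac12,\Pi)/L(\tfrac12,\Pi').
\]

Next apply Corollary \ref{c:Omega} to $\sigma=1\boxplus\chi$, with $\ell_2=1$ and $\ell_1=2a_2$. The value $L(a_2,\Pi)L(a_2,\Pi')$ is non-zero, by \eqref{Bfactor} if $a_2=\frac12$ and by absolute convergence otherwise. Together with \eqref{JST}, this gives the formula for $\Omega$. By Proposition \ref{p:product}, $c^+c^-\sim\pi^{-8}L(\frac12,\Pi)L(\frac12,\Pi')$. The product and the quotient determine $c^\pm$ up to $\Qb^\times$.
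\end{proof}

\section{A motivic interpretation of the non-critical values}

\subsection{Beilinson's determinant}\label{s:det}
We treat two cases together.

\smallskip
(I) Let $\sigma$ come from a newform of trivial character and even weight $\ell<k_1$, and put $b=\frac12(\ell-1)$. Let $\W_q$ be the $q$-th symmetric power sheaf on $Y$, twisted to weight $0$, and let $M(\sigma)$ be the $\sigma_f$-part of $H^1(Y,\W_{\ell-2})$. We take $N=M\otimes M(\sigma)$, of weight $w=4$. Thus $L(N,s)=L(s-2,\Pi\times\sigma)$. Let $m\ge4$ be an integer with
\begin{equation}\label{rangeI}
|a_2-b|<m-2\le\min(a_2+b,\,a_1-b).
\end{equation}
Put $F^+=F^2M_{dR}\otimes M(\sigma)_{dR}$ and $\omega=\omega^g\otimes\omega_\sigma$, where $\omega_\sigma\in M(\sigma)_{dR}$ is a non-zero holomorphic class.

\smallskip
(II) We take $N=M$, $w=3$, $m$ as in \eqref{range}, $F^+=F^2M_{dR}$ and $\omega=\omega^g$.

\smallskip
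Let $2n$ be the rank of $N$. The Hodge numbers show that these are exactly the integers $m>\frac w2+1$ for which $\dim N_{dR}/F^m=n+1$, that is, for which
\[
H^1_{\mathcal D}(N(m))=N_\C/(F^m+N_B(m)^+_\C)
\]
is a line. For $r$ in this line put
\[
\Reg(r)=\det(e_1,\dots,e_n,r),
\]
where $e_1,\dots,e_n$ is a basis of $N_B(m)^+$ and the determinant is taken in a basis of $N_{dR}/F^m$.

We call $r$ \emph{motivic} if it is the regulator of a class in
\[
H^5_{\mathcal M}(S\times Y,\V\boxtimes\W_{\ell-2}(m))\otimes\Qb\quad\text{or}\quad H^4_{\mathcal M}(S,\V(m))\otimes\Qb ,
\]
respectively, projected to $N$ by means of an algebraic vector of $\Pi_f\otimes\sigma_f$ or $\Pi_f$. The varieties are taken over $\Q$. Beilinson's conjecture predicts a motivic $r$ with $\Reg(r)\sim L(N,m)$ \cite[\S3]{DS}.

Represent $r$ in the $(-1)^{m-1}$-eigenspace of $F_\infty$. Both $\omega$ and $F_\infty\omega$ are orthogonal to $F^m$, so $\langle r,\omega\rangle_{dR}$ is well defined.

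\begin{lem}\label{l:det}
We have $\Reg(r)\sim c\,\Omega^{-1}\langle r,\omega\rangle_{dR}$, where $c=\pi^{4m-2}c^+c^-$ in case \textup{(I)} and $c=\pi^{2m}c^{(-1)^m}$ in case \textup{(II)}.
\end{lem}

\begin{proof}
The dual of $N_{dR}/F^m$ is $F^{w+1-m}$. It is spanned by $F^+$ and a vector congruent to $\Omega^{-1}\omega$ modulo $F^+_\C$. As $F_\infty\omega\in F^+_\C$, we may replace this vector by $\Omega^{-1}(\omega\pm F_\infty\omega)$. Choose the sign so that it is orthogonal to $N_B(m)^+$. The matrix defining $\Reg(r)$ becomes block triangular, with one diagonal entry $2\Omega^{-1}\langle r,\omega\rangle_{dR}$.

Since $F^+$ is its own annihilator, the other block is the matrix of $N_B(m)^+_\C\to N_\C/F^+_\C$. In case (II) its determinant is $c$ by definition. In case (I) we have
\[
N^\pm=(M^+\otimes M(\sigma)^\pm)\oplus(M^-\otimes M(\sigma)^\mp).
\]
So the determinant is $(2\pi i)^{4m}c^+c^-\delta^2$, where $\delta\sim\pi^{-1}$ is the period of $\det M(\sigma)=\Qb(-1)$.
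\end{proof}

\subsection{Eisenstein classes}\label{s:eis}
We recall the properties of Beilinson's Eisenstein symbol \cite{Be2,DS}. For $q\ge0$ it gives motivic classes of degree one on $Y$, with coefficients in the $q$-th symmetric power. Their regulators are represented by pairs $(\GG,\E)$ with $d\E=\frac12(\GG+\bar\GG)$.

Here $\GG$ is the holomorphic $1$-form of an Eisenstein series of weight $q+2$, and it is rational in de Rham cohomology. The components of the function $\E$ in a weight basis are non-zero algebraic multiples of the series $\pi^{-s}E(\cdot,\Phi,s)$ of \S\ref{s:nov}, with $s=\frac q2+1$ and weights $-q,-q+2,\dots,q$. With $\Qb$-coefficients every algebraic $\Phi$ occurs, provided that $(q,\varepsilon)\ne(0,1)$.

\begin{rem}
For odd $q$ the normalization to weight $0$ involves half a Tate twist. Also, depending on the conventions for the canonical model of $Y$, the series may appear twisted by $\varepsilon\circ\det$. Neither point matters below. Odd $q$ and non-trivial $\varepsilon$ occur only for a pair of classes on $S_H$ with the same $q$ and inverse characters.
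\end{rem}

By the branching law from $\SO_5$ to $\SO_4$, the representation $\Sym^{q_1}\boxtimes\Sym^{q_2}$ occurs in $V|_H$ if $q_1+q_2$ is even and
\begin{equation}\label{branch}
\tfrac12|q_1-q_2|\le a_2-\tfrac12\le\tfrac12(q_1+q_2)\le a_1-\tfrac32 .
\end{equation}
Fix such an embedding. Let $\E_1$ be as above, with $q=q_1$, on the first factor of $S_H$. On the second factor let $\GG_2$ be the de Rham rational $1$-form of $\pi^{\ell_2/2}f$, where $f$ is as in \S\ref{s:nov} and has weight $\ell_2=q_2+2$. Then $\E_1\GG_2$ is a $\V$-valued $1$-form on $S_H$.

\begin{lem}\label{l:pair}
For algebraic $v\in\Pi_f$ and the corresponding $\varphi^g$,
\[
(2\pi i)^{-2}\int_{S_H}\E_1\GG_2\wedge\omega^g(v)\sim I(\tfrac{q_1}2+1).
\]
\end{lem}

\begin{proof}
Let $X\in\wedge^3\p$ be the product of the two tangent vectors of the first factor and the antiholomorphic tangent vector of the second. Let $V_0\subset V$ be the product of $\Sym^{q_1}$ with the lowest weight line of $\Sym^{q_2}$. The integrand is obtained by applying $\gamma^g$ to $X\otimes V_0$. In $\tau^g$ the two weights add up to $-2a_2-1$, so only the component of $\E_1$ of weight $\ell_1$ contributes. This gives the formula with some algebraic constant, and we must show that $\gamma^g(X\otimes V_0)\neq0$.

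As $\gamma^g$ is a Cartan product, it suffices to treat $X$ and $V_0$ separately. The vector $X$ is a pure tensor in $\p^+\otimes\wedge^2\p^-$, so its Cartan component is non-zero.

Realize $V$ as sections on the variety of flags $\C\xi\subset\C\xi+\C\xi'$, with Lagrangian plane, in the symplectic space $\C^2\oplus\C^2$. The projection of $V$ to the relevant $K$-type is restriction to a closed $K_\C$-orbit. On this orbit $\xi$ lies in one of the two Hodge planes and $\xi'$ lies in the other.

Let $t_i$ be a linear form on the $i$-th summand, and let $\varpi$ be the symplectic form of the first summand. The highest vectors of $V$ for the Borel subgroup of $H$ defined by $t_1,t_2$ are the monomials in
\[
t_1(\xi),\quad t_2(\xi),\quad(t_1\wedge t_2)(\xi,\xi'),\quad\varpi(\xi,\xi').
\]
We get a vector of $V_0$ by taking $t_1$ generic and $t_2$ of lowest weight. This $t_2$ vanishes on the Hodge plane of $\xi'$. If both components of $\xi$ are non-zero, the same holds for $\xi'$, and none of the four factors vanishes.
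\end{proof}

We use the description of Deligne cohomology by tempered currents \cite{BCLR}, applied to fibre powers of the universal abelian schemes. It is compatible with proper push-forward. If a class is represented by a pair of currents $(\mathcal A,\mathcal B)$, with $\mathcal A\in F^m$, then its pairing with the rapidly decreasing form $\omega$ is $\mathcal B(\omega)$. For a class pushed forward from a pair of forms $(\mathcal A,\mathcal B)$ on $S_H$, this reads
\begin{equation}\label{push}
\langle r,\omega\rangle_{dR}\sim(2\pi i)^{-2}\int_{S_H}\mathcal B\wedge\omega .
\end{equation}

\subsection{The regulator formulas}

\begin{thm}\label{thm:tensor}
Let $\Pi$ be as in \S\ref{s:aut}, of any weight $k_1\ge k_2\ge3$ and any level. Let $\sigma$ come from a newform of trivial character and even weight $\ell<k_1$, and let $m\geq4$ satisfy \eqref{rangeI}. Then there is a motivic $r\in H^1_{\mathcal D}(M\otimes M(\sigma)(m))$ with
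\[
\Reg(r)\sim L(M\otimes M(\sigma),m)\neq0 .
\]
\end{thm}

\begin{proof}
Put $s=m-2$, $q_1=2s-2>0$ and $q_2=\ell-2$. Then \eqref{rangeI} is \eqref{branch}, and $s+\ell_1/2=s+a_2-b$ is a positive integer. As in \cite{HJS}, pull back an Eisenstein class from the first factor of $S_H$ and push it forward to $S\times Y$, where $S_H$ maps to $Y$ through its second factor.

In \eqref{push} we have $\mathcal B=\E_1$, and $\omega_\sigma$ supplies $\GG_2$. By Lemma \ref{l:pair} and Proposition \ref{p:zeta}, suitable data give
\[
\langle r,\omega\rangle_{dR}\sim\pi^{5/2-4s}L(s,\Pi\times\sigma).
\]
By Proposition \ref{p:product}, the factor $c\,\Omega^{-1}$ in Lemma \ref{l:det} is $\sim\pi^{4m-2-17/2}=\pi^{4s-5/2}$. The $L$-value is non-zero by absolute convergence.
\end{proof}

\begin{thm}\label{thm:spin}
Let $\Pi$ be as in \S\ref{s:aut}, and assume Hypothesis \ref{hyp}. For every integer $m$ with $a_2+\frac32<m\le a_1+\frac32$, there is a motivic $r\in H^1_{\mathcal D}(M(m))$ with
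\[
\Reg(r)\sim L(M,m)\neq0 .
\]
\end{thm}

\begin{proof}
Put $q_1=q_2=m-3$ and $s=\frac12(m-1)$. Then \eqref{branch} holds and $s+\ell_1/2=a_2+\frac12$.

By Radziwi\l\l--Yang \cite{RY}, the values $L(\frac12,\Pi\otimes\varepsilon)$ are non-zero for infinitely many Dirichlet characters of either parity. Choose such an $\varepsilon\ne1$ with $\varepsilon(-1)=(-1)^{m-1}$, and let
\[
\sigma=|\cdot|^{s-1/2}\boxplus\varepsilon|\cdot|^{1/2-s}.
\]
It corresponds to Eisenstein series of weight $q_2+2$, and
\[
L(s,\Pi\times\sigma)=L(M,m)\,L(\tfrac12,\Pi\otimes\varepsilon).
\]

As in \cite{Le,LSZ}, push forward to $S$ the cup product of Eisenstein classes on the two factors of $S_H$, the second one belonging to $\sigma$. The product formula in Deligne cohomology gives
\[
\mathcal B=\tfrac12\bigl(\E_1(\GG_2-\bar\GG_2)-(\GG_1-\bar\GG_1)\E_2\bigr).
\]
As $\omega^g$ is closed and rapidly decreasing, we may add $d(\E_1\E_2)$ to $\mathcal B$ in \eqref{push}. The $(1,0)$-part of the sum is $\E_1\GG_2$, and only this part pairs with a form of type $(1,2)$. By Lemma \ref{l:pair} and Proposition \ref{p:zeta}, suitable data give
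\[
\langle r,\omega^g\rangle_{dR}\sim\pi^{9/2-2m}L(M,m)\,L(\tfrac12,\Pi\otimes\varepsilon).
\]

By \eqref{JST} we may replace $\varepsilon$ by $\chi^{m-1}$ in the last factor. By Proposition \ref{p:periods},
\[
c\,\Omega^{-1}\sim\pi^{2m-9/2}/L(\tfrac12,\Pi\otimes\chi^{m-1}).
\]
Lemma \ref{l:det} now gives $\Reg(r)\sim L(M,m)$. This value is non-zero by absolute convergence.
\end{proof}

\begin{thebibliography}{BCLR}

\bibitem[AB]{AB} J. Adams and D. Barbasch, \emph{Genuine representations of the metaplectic group}, Compositio Math. \textbf{113} (1998).

\bibitem[AsB]{AsB} A. Ash and A. Borel, \emph{Generalized modular symbols}, Lecture Notes in Math. 1447, Springer, 1990.

\bibitem[Be1]{Be1} A. Beilinson, \emph{Higher regulators and values of $L$-functions}, J. Soviet Math. \textbf{30} (1985).

\bibitem[Be2]{Be2} A. Beilinson, \emph{Higher regulators of modular curves}, Contemp. Math. 55, AMS, 1986.

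\bibitem[Bl]{Bl} V. Blomer, \emph{Spectral summation formula for $\GSp(4)$ and moments of spinor $L$-functions}, arXiv:1602.00780.

\bibitem[BW]{BW} A. Borel and N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., AMS, 2000.

\bibitem[BCLR]{BCLR} J. I. Burgos Gil, A. Cauchi, F. Lemma and J. Rodrigues Jacinto, \emph{Tempered currents and Deligne cohomology of Shimura varieties, with an application to $\GSp_6$}, arXiv:2204.05163.

\bibitem[Ca]{Ca} A. Caraiani, \emph{Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. \textbf{161} (2012).

\bibitem[Ch1]{Ch1} S.-Y. Chen, \emph{Algebraicity of critical values of adjoint $L$-functions for $\GSp_4$}, Res. Number Theory \textbf{8} (2022).

\bibitem[Ch2]{Ch2} S.-Y. Chen, \emph{On Deligne's conjecture for symmetric sixth $L$-functions of Hilbert modular forms}, arXiv:2110.06261.

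\bibitem[CI]{CI} S.-Y. Chen and A. Ichino, \emph{On Petersson norms of generic cusp forms and special values of adjoint $L$-functions for $\GSp_4$}, arXiv:1902.06429.

\bibitem[De]{De} P. Deligne, \emph{Valeurs de fonctions $L$ et p\'eriodes d'int\'egrales}, Proc. Sympos. Pure Math. 33, Part 2, AMS, 1979.

\bibitem[DS]{DS} C. Deninger and A. Scholl, \emph{The Beilinson conjectures}, in: $L$-functions and arithmetic, Cambridge Univ. Press, 1991.

\bibitem[FC]{FC} G. Faltings and C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem[FK]{FK} J. Faraut and A. Kor\'anyi, \emph{Analysis on symmetric cones}, Oxford Univ. Press, 1994.

\bibitem[Fu]{Fu} M. Furusawa, \emph{On the theta lift from $\SO_{2n+1}$ to $\widetilde{\operatorname{Sp}}_n$}, J. Reine Angew. Math. \textbf{466} (1995).

\bibitem[FM1]{FM1} M. Furusawa and K. Morimoto, \emph{Refined global Gross--Prasad conjecture on special Bessel periods and B\"ocherer's conjecture}, arXiv:1611.05567.

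\bibitem[FM2]{FM2} M. Furusawa and K. Morimoto, \emph{On the Gross--Prasad conjecture with its refinement for $(\SO(5),\SO(2))$ and the generalized B\"ocherer conjecture}, arXiv:2205.09503.

\bibitem[GI]{GI} W. T. Gan and A. Ichino, \emph{The Shimura--Waldspurger correspondence for $\Mp_{2n}$}, Ann. of Math. \textbf{188} (2018).

\bibitem[GS]{GS} W. T. Gan and G. Savin, \emph{Representations of metaplectic groups I: epsilon dichotomy and local Langlands correspondence}, Compos. Math. \textbf{148} (2012).

\bibitem[GT]{GT} W. T. Gan and S. Takeda, \emph{A proof of the Howe duality conjecture}, J. Amer. Math. Soc. \textbf{29} (2016).

\bibitem[GeT]{GeT} T. Gee and O. Ta\"ibi, \emph{Arthur's multiplicity formula for $\GSp_4$ and restriction to $\operatorname{Sp}_4$}, J. \'Ec. polytech. Math. \textbf{6} (2019).

\bibitem[GHL]{GHL} H. Grobner, M. Harris and E. Lapid, \emph{Whittaker rational structures and special values of the Asai $L$-function}, Contemp. Math. 664, AMS, 2016.

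\bibitem[Ha]{Ha} M. Harris, \emph{Occult period invariants and critical values of the degree four $L$-function of $\GSp(4)$}, in: Contributions to automorphic forms, geometry, and number theory, Johns Hopkins Univ. Press, 2004.

\bibitem[Ho]{Ho} R. Howe, \emph{Transcending classical invariant theory}, J. Amer. Math. Soc. \textbf{2} (1989).

\bibitem[HJS]{HJS} C.-Y. Hsu, Z. Jin and R. Sakamoto, \emph{Euler systems for $\GSp_4\times\GL_2$}, arXiv:2011.12894.

\bibitem[JST]{JST} D. Jiang, B. Sun and F. Tian, \emph{Period relations for standard $L$-functions of symplectic type}, arXiv:1909.03476.

\bibitem[Le]{Le} F. Lemma, \emph{On higher regulators of Siegel threefolds II: the connection to the special value}, Compos. Math. \textbf{153} (2017).

\bibitem[LPSZ]{LPSZ} D. Loeffler, V. Pilloni, C. Skinner and S. L. Zerbes, \emph{Higher Hida theory and $p$-adic $L$-functions for $\GSp_4$}, Duke Math. J. \textbf{170} (2021).

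\bibitem[LR]{LR} D. Loeffler and \'O. Rivero, \emph{Algebraicity of $L$-values for $\GSp_4\times\GL_2$ and $\GSp_4\times\GL_2\times\GL_2$}, arXiv:2303.16114.

\bibitem[LSZ]{LSZ} D. Loeffler, C. Skinner and S. L. Zerbes, \emph{Euler systems for $\GSp(4)$}, arXiv:1706.00201.

\bibitem[LZ]{LZ} D. Loeffler and S. L. Zerbes, \emph{On the Bloch--Kato conjecture for $\GSp(4)\times\GL(2)$}, arXiv:2106.14511.

\bibitem[Mo]{Mo} T. Moriyama, \emph{Entireness of the spinor $L$-functions for certain generic cusp forms on $\GSp(2)$}, Amer. J. Math. \textbf{126} (2004).

\bibitem[No]{No} M. Novodvorsky, \emph{Automorphic $L$-functions for symplectic group $\GSp(4)$}, Proc. Sympos. Pure Math. 33, Part 2, AMS, 1979.

\bibitem[RY]{RY} M. Radziwi\l\l\ and L. Yang, \emph{Non-vanishing of twists of $\GL_4(\A_\Q)$ $L$-functions}, arXiv:2304.09171.

\bibitem[Su]{Su} B. Sun, \emph{Cohomologically induced distinguished representations and cohomological test vectors}, Duke Math. J. \textbf{168} (2019).

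\bibitem[Wa]{Wa} J.-L. Waldspurger, \emph{Correspondance de Shimura}, J. Math. Pures Appl. \textbf{59} (1980).

\bibitem[We]{We} R. Weissauer, \emph{Four dimensional Galois representations}, Ast\'erisque \textbf{302} (2005).

\end{thebibliography}

\end{document}
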